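\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem*{main}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\Sd}{\mathfrak S_d}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\et}{\mathrm{et}}

\title{Nilpotent K\"ahler groups of class three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth complex projective surfaces whose fundamental groups are torsion-free nilpotent of class exactly $3$, and others of class exactly $4$. This answers a question of Campana from 1995 and disproves the conjecture that nilpotent K\"ahler groups are virtually two-step nilpotent. The examples of class $4$ also show that a solvable K\"ahler group need not be virtually metabelian.
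\end{abstract}

\maketitle

\section{Introduction}

A \emph{K\"ahler group} is the fundamental group of a compact K\"ahler manifold. Hasegawa \cite{Has} proved that a compact solvmanifold with a K\"ahler structure is a finite quotient of a complex torus. Behind his note lies the question of which solvable groups are K\"ahler when the manifold is not required to be a solvmanifold.

Arapura and Nori \cite{AN} showed that polycyclic K\"ahler groups are virtually nilpotent, and Delzant \cite{De} extended this to all solvable K\"ahler groups. So, up to finite index, the question is about torsion-free nilpotent groups. Non-abelian examples exist, by work of Sommese and Van de Ven \cite{SV}, Campana \cite{Ca}, and Carlson and Toledo \cite{CT}. All of them have class $2$. Campana \cite{Ca} asked whether class at least $3$ can occur; see also \cite{CT}. The expected negative answer is recorded as Campana's conjecture in \cite{R1,R2}.

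The two-step bound is known under various additional hypotheses. It holds when a higher Albanese map of level at least $3$ is dominant \cite{R1}, for aspherical varieties \cite{R2}, and for special varieties \cite{CDHP,JL}. In the other direction, Polevoy and Rogov \cite{PR} recently found an \emph{affine} surface whose fundamental group is virtually torsion-free nilpotent of class $3$. They report that Shimoji has quasi-projective examples of higher class, and they note that the compact problem remains open. We settle it.

\begin{main}
For $c=3$ and for $c=4$ there is a smooth complex projective surface whose fundamental group is torsion-free and nilpotent of class exactly $c$. In each case infinitely many commensurability classes of groups occur. The groups of class $4$ can be chosen not to be virtually metabelian.
\end{main}

Products with projective spaces give examples in every dimension at least $2$. The class of a finitely generated torsion-free nilpotent group does not change on passing to a subgroup of finite index, so these groups are not virtually two-step nilpotent. Torsion-freeness is the essential point, since by a theorem of Serre every finite group is K\"ahler. (The class $3$ computation in \cite{ATV} is a statement about a group with torsion allowed. The torsion-free problem is the one posed in \cite{PR,Sh}.) We do not decide whether every class occurs.

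\subsection*{The idea}
Let $P\to A$ be a fibre power of the Poincar\'e $\C^*$-bundle, viewed as a family of semiabelian varieties over an abelian variety $A$. The group $\Lambda=\pi_1(A)$ acts unipotently on the fundamental group $R$ of a fibre, with Jordan blocks of size at most $2$. On $\bigwedge^2R$ it can have blocks of size $3$. If $\bigwedge^2R$ can be made to appear inside a commutator subgroup, we get class $4$.

We replace $P$ by a variety $Z$ with the same fundamental group that is finite over the total space of a sum of copies of a very ample line bundle on $A$. We fibre $Z$ in affine curves, and let $Y$ be the variety of ordered zeros of a monic equation on these curves. Three things then happen.
\begin{itemize}
\item A transfer argument produces the extension by $\bigwedge^2R$.
\item Two halves of the zeros can be moved independently. This forces a fibre of $Y\to A$ to have nilpotent fundamental group.
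\item Although those fibres are affine, $Y$ has a projective compactification with boundary of codimension at least $3$. So a general surface section is compact.
\end{itemize}

Cutting a $\C^*$-bundle with small boundary by linear sections is the method of \cite{Ca,CT}. Central extensions by a Schur multiplier were found in fundamental groups of Galois closures by Liedtke \cite{Li}, who suggested using Galois closures to obtain nilpotent groups of large class. The use of traces on Galois closures to create cup-product relations appears in \cite{BPS}. The new ingredients here are the application of this mechanism to a family of \emph{affine} varieties with unipotent monodromy, done so that the boundary stays small, and the argument that controls the whole fundamental group.

\section{Tools}

Varieties are complex, irreducible and quasi-projective. We write $\gamma_1G=G$ and $\gamma_{j+1}G=[G,\gamma_jG]$. We use the following known results.

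\begin{enumerate}
\item[(T1)] Removing a proper closed analytic subset from a connected complex manifold gives an inclusion that is surjective on $\pi_1$. It is bijective on $\pi_1$ if the subset has codimension at least $2$.

\item[(T2)] (Nori \cite[Lemma 1.5]{No}.) A dominant morphism $M\to N$ of smooth varieties is a topological fibre bundle over a dense Zariski open subset of $N$. Suppose that its general fibre $F$ is connected and that every fibre contains a point where the morphism is smooth. Then $\pi_1(F)\to\pi_1(M)\to\pi_1(N)\to1$ is exact.

\item[(T3)] (Bertini; Goresky--MacPherson \cite[Part II, \S1.2]{GM}.) Let $M$ be a smooth variety with a quasi-finite morphism to a projective space. Let $M'$ be the preimage of a general linear subspace of codimension $\dim M-j$. Then $M'$ is smooth, it is connected if $j\ge1$, and $\pi_1(M')\to\pi_1(M)$ is an isomorphism if $j\ge2$.

\item[(T4)] (\cite{AN}; see also \cite{De}.) If the fundamental group of a smooth projective variety is polycyclic, then it is virtually nilpotent.

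\item[(T5)] (Morgan \cite{Mo}, Hain \cite{Hain}.) The rational Malcev Lie algebra $\g(M)$ of the fundamental group of a smooth pointed variety $M$ has a functorial mixed Hodge structure compatible with the bracket. It satisfies $\g(M)=W_{-1}\g(M)$ and induces the usual mixed Hodge structure on $H_1(M,\Q)$, whose weights lie in $\{-1,-2\}$.
\end{enumerate}

We also need a form of the usual uniform position argument.

\begin{lemma}\label{mono}
Let $C$ be a smooth irreducible curve and $\mathcal L$ a line bundle on $C$. Let $F_0+M$ be a finite-dimensional affine space of sections of $\mathcal L$ whose zero schemes form a finite flat family of degree $k$. Suppose that $M\to H^0(\xi,\mathcal L|_\xi)$ is onto for every subscheme $\xi\subset C$ of length at most $4$. Then the general member has $k$ distinct zeros, and their monodromy group is $\mathfrak S_k$.
\end{lemma}

\begin{proof}
By counting dimensions, the members with a multiple zero form a nonempty set of codimension $1$. Those with a triple zero or two multiple zeros form a set of codimension at least $2$. So some member has one double zero and all its other zeros simple. The variety $\{(F,p):F(p)=0\}$ is an affine-space bundle over $C$. It is therefore smooth, hence locally irreducible, and the local monodromy near this member contains a transposition.

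The variety of triples $(F,p,p')$ with $p\ne p'$ and $F(p)=F(p')=0$ is an affine-space bundle over the complement of the diagonal in $C^2$, so it is irreducible. Hence the monodromy group is $2$-transitive. A $2$-transitive group containing a transposition is the symmetric group.
\end{proof}

\section{The construction}

Fix a simple abelian variety $A$ of dimension $n\ge3$, a symmetric very ample line bundle $L$ on $A$, and an integer $e\ge1$. Put $\Lambda=\pi_1(A)$. The case $e=1$ will give class $3$, and $e\ge2$ will give class $4$. We identify vector bundles with their total spaces, and also write $L$ for its pullback to any variety over $A$. The fibre over $z\in A$ of a variety over $A$ is indicated by a subscript $z$.

\subsection{The Poincar\'e bundle}
Let $(z,w)$ be the coordinates on $A\times A$. Write $L[z]$, $L[w]$, $L[w\pm z]$ for the pullbacks of $L$ by the indicated maps, and set
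\[
\mathcal P=L[w+z]\otimes L[w]^{-1}\otimes L[z]^{-1}.
\]
Since $L$ is symmetric, the theorem of the cube gives
\begin{equation}\label{cube}
L[w+z]\otimes\mathcal P^{-1}\cong L[w]\otimes L[z]\cong L[w-z]\otimes\mathcal P .
\end{equation}

Let $P_1$ be the complement of the zero section in $\mathcal P$, regarded as a variety over $A$ by means of $z$. It is a topological fibre bundle over $A$, with a section lying over $w=0$. Its fibres are semiabelian varieties, extensions of $A$ by $\C^*$. Thus $\pi_1(P_1)=R_1\rtimes\Lambda$, where $R_1$ is abelian and fits in an exact sequence
\[
0\to\Z\tau\to R_1\to\Lambda\to0,\qquad r\mapsto\bar r .
\]
Commutators in $\pi_1(P_1)$ are given by $c_1(\mathcal P)$. Hence the action of $\Lambda$ is
\begin{equation}\label{action}
\lambda\cdot r=r+E(\lambda,\bar r)\,\tau ,
\end{equation}
where $E=\pm c_1(L)$ is a nondegenerate alternating form on $\Lambda$.

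Let $P$ be the $e$-fold fibre power of $P_1$ over $A$. It is aspherical, and $\pi_1(P)=R\rtimes\Lambda$ with $R=R_1^e$. Let $\tau_1,\dots,\tau_e\in R$ be the copies of $\tau$. They span $W_{-2}H_1(P_z,\Q)$.

\subsection{A finite cover of a vector bundle}

\begin{lemma}\label{Z}
There are an open set $A^\circ\subset A$ with finite complement, an integer $\nu\ge3$, a smooth variety $Z$, and morphisms over $A^\circ$
\[
P|_{A^\circ}\longleftarrow Z\longrightarrow V:=L^{\oplus\nu}|_{A^\circ},
\]
of which the first is an affine-space bundle and the second is finite, flat and surjective.
\end{lemma}

\begin{proof}
By taking fibre powers over $A^\circ$, it suffices to treat $e=1$. Choose sections $s_0,\dots,s_n$ of $L$ with no common zero, and a basis $\sigma_1,\dots,\sigma_h$ of $H^0(A,L)$. Put $\nu=(n+1)h$.

Write a point of $P_1\times_AL^{\oplus\nu}$ as $(z,w,t,a)$, with $0\ne t\in\mathcal P_{(z,w)}$ and $a=(a_{ij})$, $a_{ij}\in L_z$. Define $Z$, for now over all of $A$, by
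\begin{equation}\label{eqZ}
t^{-1}s_i(w+z)+t\,s_i(w-z)+\sum_{j=1}^h a_{ij}\sigma_j(w)=0,\qquad 0\le i\le n .
\end{equation}
These equations make sense by \eqref{cube}. They are $n+1$ independent affine-linear equations in $a$. So $Z\to P_1$ is an affine-space bundle, and $Z$ is smooth of dimension $n+\nu$.

Choose Hermitian metrics. The three terms of \eqref{eqZ} are vectors indexed by $i$. Uniformly on $A\times A$, the first has norm comparable to $|t|^{-1}$, the second has norm comparable to $|t|$, and the third has norm $O(|a|)$. So $|t|$ and $|t|^{-1}$ are bounded when $a$ is bounded. Hence $Z\to L^{\oplus\nu}$ is proper.

Suppose that the fibre over $(z,a)$ contains a complete curve, with normalization $C$. Then $w:C\to A$ is nonconstant, and $t$ trivializes the pullback to $C$ of $\mathcal P|_{\{z\}\times A}$. So $z$ lies in the kernel of the nonzero homomorphism
\[
A\xrightarrow{\ \phi_L\ }\operatorname{Pic}^0(A)\xrightarrow{\ w^*\ }\operatorname{Pic}^0(C).
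\]
Since $A$ is simple, this kernel is finite, so $z$ is a torsion point. The set of $z$ for which some fibre has positive dimension is thus constructible and countable, hence finite. Let $A^\circ$ be its complement. Over $A^\circ$ we have a finite morphism between smooth varieties of the same dimension, which is flat and surjective.
\end{proof}

In particular each $Z_z$ is a smooth affine variety with $\pi_1(Z_z)=R$. Let $\delta$ be the degree of $Z\to V$.

\subsection{A family of affine curves}
Fix a countable Zariski dense subset $\Omega\subset A^\circ$. After a constant linear change of coordinates in $V=L\otimes\C^\nu$, write
\[
V=B\times_{A^\circ}L,\qquad B=L^{\oplus(\nu-1)}|_{A^\circ}.
\]
Let $\beta:Z\to B$ and $x\in H^0(Z,L)$ be the two components of $Z\to V$, and put $C_b=\beta^{-1}(b)$. After trivializing $L$ at the image of $b$, the map $x:C_b\to\C$ is finite and flat of degree $\delta$.

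We choose the coordinates so that the following hold for every $z\in\Omega$.
\begin{enumerate}
\item[(C1)] For every $b\in B_z$, the map $x:C_b\to\C$ is \'etale over all but finitely many points.
\item[(C2)] For general $b\in B_z$, the curve $C_b$ is smooth and connected.
\item[(C3)] For a general affine line $\ell\subset B_z$, the surface $\beta^{-1}(\ell)$ is smooth and connected, and its inclusion in $Z_z$ is an isomorphism on $\pi_1$.
\end{enumerate}
These are conditions on the direction of the fibres of $V\to B$, which is a point of $\PP^{\nu-1}$. For fixed $z$ they hold on a dense Zariski open set of directions. For (C1), avoid the points at infinity of a hypersurface containing the branch locus of $Z_z\to V_z$. For (C2) and (C3), apply (T3) to $Z_z\to V_z$. Since $\Omega$ is countable, one direction works for all $z\in\Omega$.

By (C2) and the density of $\Omega$, the generic fibre of $\beta$ is a smooth geometrically irreducible affine curve over $\C(B)$. Let $g$ be the genus of its smooth completion, and let $D$ be the polar divisor of $x$. It has degree $\delta$ and is supported on the set of all points at infinity.

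\subsection{A monic equation}
The pullbacks of $L$ to $B$ and $V$ are ample, since these varieties are affine over $A^\circ$. So there are finitely many sections $u_l\in H^0(Z,L^{a_l})$, with $a_l\ge0$, that generate $\OO_Z$ as an $\OO_V$-module in local trivializations of $L$.

Choose $j_0\ge1$ such that $(j_0-1)\delta\ge2g-1$ and all the $u_l$ lie in $H^0(j_0D)$ on the generic fibre. By clearing denominators in a basis of $H^0(j_0D)$ and enlarging the list, we may assume that the $u_l$ span $H^0(j_0D)$ over $\C(B)$. There is then a dense open set $B^\circ\subset B$ such that, for $b\in B^\circ$, the curve $C_b$ is smooth and connected, its completion $\bar C_b$ has genus $g$, and the $u_l$ span $H^0(\bar C_b,j_0D_b)$. Here $D_b$ is the polar divisor of $x$ on $\bar C_b$.

Let $M_j\subset\beta_*\OO_Z$ be the $\OO_B$-submodule generated locally by the $x^iu_l$ with $0\le i\le j$. Let $M_j(b)$ be its image in $\OO(C_b)$. The $M_j$ exhaust $\beta_*\OO_Z$, so we can fix an integer $c_0\ge\max(j_0,\max_l a_l)$ with
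\[
1\in M_{c_0},\qquad M_0\cdot M_0\subset M_{c_0}.
\]
Take an even integer $m\ge2c_0+2$ and put
\[
d=m\delta,\qquad k=d/2\ge2,\qquad \mu=m-c_0-1+j_0<m,\qquad M(b)=M_{m-c_0-1}(b).
\]
We take $m$ so large that $\mu\delta\ge k+2g+3$.

\begin{lemma}\label{linear}
\begin{enumerate}
\item[(a)] If $b\in B^\circ$, then $M(b)=H^0(\bar C_b,\mu D_b)$. This space surjects onto $\OO(\xi)$ for every subscheme $\xi\subset C_b$ of length at most $k+4$.
\item[(b)] For every $b\in B$, the space $M(b)$ contains the constants. It surjects onto $\OO(C_b)/(\varphi(x))$ for every nonzero polynomial $\varphi$ of degree at most $m/2+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $j\ge j_0$, the spaces $H^0(jD_b)$ and $xH^0(jD_b)$ intersect in $xH^0((j-1)D_b)$. By Riemann--Roch their sum is $H^0((j+1)D_b)$. Induction gives the first assertion. The second holds because $\deg(\mu D_b-\xi)\ge2g-1$.

(b) We have $c_0\le m-c_0-1$, which gives the constants. The quotient by $\varphi(x)$ is spanned by the $x^iu_l$ with $i\le m/2$, and $m/2\le m-c_0-1$.
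\end{proof}

Let $h_1,\dots,h_N\in H^0(Z,L^{m-1})$ be all the products $x^iu_l\sigma$, where $0\le i\le m-c_0-1$ and $\sigma$ runs through a basis of $H^0(A,L^{m-1-i-a_l})$. The exponents here are nonnegative, so these bundles are globally generated. Hence the restrictions of the $h_j$ to $C_b$ span $M(b)$ for every $b$.

Put
\[
S=B\times_{A^\circ}L^{\oplus N}=L^{\oplus(\nu-1+N)}|_{A^\circ}.
\]
To $s=(b,v)\in S$ attach the following section of $L^m$ on $C_b$:
\[
F_s=x^m+f_v,\qquad f_v=\sum_jv_jh_j .
\]
Let $I\subset S\times_BZ$ be the scheme of pairs $(s,p)$ with $F_s(p)=0$.

\begin{lemma}\label{finite}
The map $I\to S$ is finite and flat of degree $d$. The open set $S^\et$ over which it is \'etale meets $S_z$ for every $z\in A^\circ$. Its monodromy group is $\Sd$.
\end{lemma}

\begin{proof}
Pull the modules $M_j$ back to $S$. Modulo $F_s$ we have
\[
x^{m+i}u_l\equiv-x^iu_lf_v\in M_{m+i-1}\qquad(i\ge0).
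\]
So $M_{m-1}$ generates $\OO_I$ over $\OO_S$, and the affine morphism $I\to S$ is finite.

The $h_j$ have no common zero, so $I\to Z$ is an affine-space bundle. Thus $I$ is smooth of dimension $\dim S$, and $I\to S$ is flat. The fibre over $(b,0)$ has length $m\delta=d$.

For any $z\in A^\circ$, the map $Z_z\to V_z$ is generically \'etale. So for general $b\in B_z$ and a general constant $u$, the function $x^m-u$ has reduced zero scheme on $C_b$. It is of the form $F_s$ by Lemma \ref{linear}(b).

The last assertion follows from Lemmas \ref{mono} and \ref{linear}(a), applied to one $b\in B^\circ$.
\end{proof}

Let $Y^\et\to S^\et$ be the connected Galois cover, with group $\Sd$, that parametrizes the orderings of the zeros of $F_s$. Let $Y$ be the normalization of $S$ in $Y^\et$. Then $Y/\Sd=S$. Since $I\to S$ is finite, the $d$ zeros extend to morphisms
\[
p_1,\dots,p_d:Y\to Z
\]
over $B$, which are permuted by $\Sd$.

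\section{The fundamental group of a fibre}

For $z$ in a dense Zariski open subset of $A^\circ$ the following hold:
\begin{itemize}
\item $B^\circ$ meets $B_z$;
\item $Y_z$ is normal, and is the normalization of $S_z$ in the connected cover $Y^\et_z$;
\item $(Y_z)_\reg=Y_z\cap Y_\reg$, and this is a general fibre of $Y_\reg\to A^\circ$ in the sense of (T2).
\end{itemize}
Fix such a $z$ in $\Omega$ and trivialize $L_z$. Put
\[
\Phi=(Y_z)_\reg,\qquad G=\pi_1(\Phi),\qquad R^d_0=\Big\{(r_i)\in R^d:\sum r_i=0\Big\}.
\]
The maps $p_i$ induce a homomorphism $\psi:G\to\pi_1(Z_z)^d=R^d$.

\begin{prop}\label{fibre}
The image of $\psi$ is $R_0^d$, and its kernel is central. In particular $G$ is nilpotent of class at most $2$. If $r\in R$, and two elements of $G$ have images in $(\Z r)^d$, then their commutator has order at most $2$.
\end{prop}

\begin{proof}
\emph{Step 1: fixing half of the zeros.}
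Let $\mathcal C\subset Z_z$ be the open set where $\beta:Z_z\to B_z$ is smooth, and let $\mathcal C^k$ be its $k$-fold fibre power over $B_z$. It is smooth over $B_z$ with irreducible general fibre, so it is a smooth variety.

A point $p\in\mathcal C^k$ over $b$ defines a Cartier divisor $[p]$ of degree $k$ on $C_b$. Call $p$ \emph{free} if $M(b)\to\OO([p])$ is onto. This is an open condition. Consider
\[
Y'=\{(s,p,q):\ s\in S_z,\ \operatorname{div}F_s=[p]+[q],\ p\text{ is free},\ [q]\text{ is reduced}\}.
\]
The divisors $[p]$ and $[q]$ are allowed to meet.

The pairs $(s,p)$ with $p$ free and $F_s$ vanishing on $[p]$ form an affine-space bundle over the free locus. Its total space has dimension $\dim S_z$. Over it, the residual divisors $\operatorname{div}F_s-[p]$ form a finite flat family. The space $Y'$ is the \'etale cover of orderings over the open set where they are reduced. (A reduced Cartier divisor on $C_b$ lies in the smooth locus.) Hence $Y'$ is smooth, and so is the map
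\[
Y'\to\mathcal C^k,\qquad(s,p,q)\mapsto p .
\]

The map $Y'\to S_z$ is quasi-finite, so each component of $Y'$ dominates $S_z$. Over $S^\et_z$, the space $Y'$ is an open subset of $Y^\et_z$. By Zariski's main theorem, $Y'$ is an open subset of $Y_z$, and thus of $\Phi$.

Let $U\subset\mathcal C^k$ be the image of $Y'$; it is open. For $b\in B^\circ\cap B_z$ and any $p\in C_b^k$, Lemma \ref{linear}(a) shows that $p$ is free and that Lemma \ref{mono} applies to the residual divisors, with $\mathcal L=\OO(-[p])$. So $U\supset C_b^k$, and the fibre of $Y'\to U$ over $p$ is connected.

We also need the following property of the remaining fibres.
\begin{enumerate}
\item[$(*)$] For every $b\in B_z$ there are $y_2,\dots,y_k\in\mathcal C\cap C_b$ such that $(y,y_2,\dots,y_k)\in U$ for all but finitely many $y\in C_b$.
\end{enumerate}
By (C1), choose a constant $u$ such that $x^m-u$ has reduced zero scheme on $C_b$. Its zeros form $m$ fibres of $x$, each with $\delta$ points. Take distinct $y_2,\dots,y_k$ in the first $m/2$ of these fibres. If $y$ lies in the next fibre, then $(y,y_2,\dots,y_k)$ is free by Lemma \ref{linear}(b), and its residual divisor in $\operatorname{div}(x^m-u)$ is reduced. So it lies in $U$. Every irreducible component of $C_b$ meets that fibre of $x$, and $U$ is Zariski open. This proves $(*)$.

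\medskip
\emph{Step 2: the natural map $\pi_1(U)\to R^k$ is an isomorphism.}
Take a general line $\ell\subset B_z$ as in (C3) and a general point $b_0\in\ell$. Put $\Sigma=\beta^{-1}(\ell)$ and $\Pi=\pi_1(C_{b_0})$. The map $U\to B_z$ is smooth, it is surjective by $(*)$, and $B_z$ is an affine space. By (T2), $\Pi^k\to\pi_1(U)$ is onto.

Choose a finite set $\{b_j\}\subset\ell\setminus\{b_0\}$, containing $\ell\setminus B^\circ$, outside which $\Sigma\to\ell$ is a fibre bundle. Join small discs $\Delta_j$ around the $b_j$ to $b_0$ by arcs that meet only at $b_0$. Transport along the arcs gives homomorphisms
\[
\Pi\to\pi_1(\beta^{-1}\Delta_j).
\]

For each $j$, extend the points $y_2,\dots,y_k\in C_{b_j}$ given by $(*)$ to holomorphic sections $y_i(\cdot)$ over $\Delta_j$, shrinking the disc if necessary. By (T1), $\pi_1(\beta^{-1}\Delta_j)$ is generated by $\Pi$ and a lift of a circle around $b_j$. The lift along a section is null-homotopic. So $\Pi\to\pi_1(\beta^{-1}\Delta_j)$ is onto; let $N_j$ be its kernel.

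The surface $\Sigma$ is homotopy equivalent to the preimage of the union of the discs and arcs. Van Kampen's theorem and (C3) give
\[
\Pi\big/\textstyle\prod_jN_j=\pi_1(\Sigma)=R .
\]

By $(*)$, and since $\Delta_j\setminus\{b_j\}\subset B^\circ$, the map
\[
y\longmapsto\big(y,\,y_2(\beta y),\dots,y_k(\beta y)\big)
\]
sends the complement of a finite set in $\beta^{-1}\Delta_j$ into $U$. Removing a finite set from a smooth complex surface does not change $\pi_1$. Moreover, along the arcs $U$ is the fibre power of the bundle $\Sigma\to\ell$. Therefore $N_j$, placed in the first factor of $\Pi^k$, dies in $\pi_1(U)$. By symmetry the same holds in every factor.

So $\Pi^k\to\pi_1(U)$ factors through a surjection $R^k\to\pi_1(U)$. Its composite with $\pi_1(U)\to R^k$ is the identity. This completes Step 2.

\medskip
\emph{Step 3: two commuting subgroups.}
Choose as base point a general $(s,p,q)\in Y^\et_z$, lying over a point $b\in B^\circ$. Define
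\begin{align*}
\Phi_1&=\{(s',p',q):\operatorname{div}F_{s'}=[p']+[q],\ [p']\text{ reduced}\},\\
\Phi_2&=\{(s',p,q'):\operatorname{div}F_{s'}=[p]+[q'],\ [q']\text{ reduced}\}.
\end{align*}
Both lie in $Y'$. Let $H_i\subset G$ be the image of $\pi_1(\Phi_i)$.

The variety $\Phi_2$ is a general fibre of $Y'\to U$. By (T2) and Step 2, the image of $\pi_1(\Phi_2)$ in $\pi_1(Y')$ is the kernel of $\pi_1(Y')\to R^k$. This last map factors through the surjection $\pi_1(Y')\to G$. Exchanging the two halves gives the corresponding statement for $\Phi_1$. Hence
\begin{equation}\label{H}
H_1=\psi^{-1}(R^k\times0),\qquad H_2=\psi^{-1}(0\times R^k),
\end{equation}
and $\psi(G)$ projects onto the first $k$ factors of $R^d$.

We claim that $H_1$ and $H_2$ commute. Write $F=F_s$. A point of $\Phi_1$ has equation $F+f_{v_1}$, with $f_{v_1}$ vanishing on $[q]$. A point of $\Phi_2$ has equation $F+f_{v_2}$, with $f_{v_2}$ vanishing on $[p]$. Here $v_1,v_2\in\C^N$. Then
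\begin{equation}\label{product}
\frac{(F+f_{v_1})(F+f_{v_2})}{F}=F+f_{v_1}+f_{v_2}+\frac{f_{v_1}f_{v_2}}F .
\end{equation}
The last term is regular on $C_b$. Since $\mu<m$, the polar divisor of $F$ is exactly $mD_b$. So the last term lies in
\[
H^0((2\mu-m)D_b)\subset H^0(\mu D_b)=M(b).
\]
The function \eqref{product} has divisor $[p']+[q']$ on $C_b$.

Choose a linear right inverse $\iota:M(b)\to\C^N$ of $v\mapsto f_v$. We obtain a morphism $\Phi_1\times\Phi_2\to Y'$ given by
\[
\big((s+v_1,p',q),(s+v_2,p,q')\big)\longmapsto\big(s+v_1+v_2+\iota(f_{v_1}f_{v_2}/F),\ p',\ q'\big).
\]
On the two axes through the base point it restricts to the inclusions of $\Phi_1$ and $\Phi_2$. Thus $[H_1,H_2]=1$.

\medskip
\emph{Step 4: symmetry.}
The group $\Sd$ acts on $\Phi$. So every permutation of the factors of $R^d$ is induced, through $\psi$, by an automorphism of $G$.

Given $r\in R$, the group $\psi(G)$ contains an element with first two coordinates $(r,0)$. Subtracting its image under the transposition $(1\,2)$ gives $(r,-r,0,\dots,0)$. Hence $\psi(G)\supset R^d_0$. Conversely, the sum of the $d$ maps from $Y_z$ to the semiabelian variety $P_z$ is $\Sd$-invariant. It therefore factors through the affine space $S_z$ and is trivial on $\pi_1$. So $\psi(G)=R^d_0$.

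By \eqref{H}, the kernel $K$ of $\psi$ is $H_1\cap H_2$. By Step 3, its centralizer contains $H_1$, and in particular $K$. The image of the centralizer in $R_0^d$ is $\Sd$-invariant and contains every $(r,-r,0,\dots,0)$, so it is all of $R^d_0$. Thus $K$ is central.

Commutators now define an alternating biadditive pairing $\omega:R_0^d\times R_0^d\to K$. Fix $r\in R$, and let $r_{ij}$ have $r$ in position $i$, $-r$ in position $j$, and $0$ elsewhere. By Step 3 and symmetry, $\omega(r_{ij},r_{hl})=0$ when the four indices are distinct. Therefore, for distinct $1,j,l,h$,
\[
\omega(r_{1j},r_{1l})=\omega(r_{1h},r_{1l})=\omega(r_{1h},r_{1j})=\omega(r_{1l},r_{1j})=-\omega(r_{1j},r_{1l}).
\]
The $r_{1j}$ generate $(\Z r)^d\cap R^d_0$, so $2\omega$ vanishes on this subgroup.
\end{proof}

\section{The projective surface}

By Lemma \ref{finite}, every fibre of $Y_\reg\to A^\circ$ meets $Y^\et$, where this map is smooth. So (T1) and (T2) give an exact sequence
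\begin{equation}\label{exact}
G\to\pi_1(Y_\reg)\to\Lambda\to1 .
\end{equation}
The group $G$ is finitely generated, and it is nilpotent by Proposition \ref{fibre}. Hence $\pi_1(Y_\reg)$ is polycyclic.

\begin{prop}\label{surface}
There are a smooth projective surface $X$, a morphism $X\to Y$, and a surjection $\pi_1(Y_\reg)\to\pi_1(X)$ whose composite with $\pi_1(X)\to\pi_1(Y)$ is the natural map.
\end{prop}

\begin{proof}
Recall that $S=L^{\oplus\rho}|_{A^\circ}$ with $\rho=\nu-1+N$. The map
\[
(z,a_1,\dots,a_\rho)\longmapsto[\sigma_1(z):\dots:\sigma_h(z):a_1:\dots:a_\rho]
\]
identifies $L^{\oplus\rho}$ with the complement of the vertex $\PP^{\rho-1}$ in a projective cone $\bar S$ over $A$. The set $\bar S\setminus S$ consists of the vertex and finitely many fibres of dimension $\rho$. Since $\dim\bar S=n+\rho$, it has codimension at least $n\ge3$.

Let $\bar Y$ be the normalization of $\bar S$ in $\C(Y)$. It is finite over $\bar S$, so it is projective, and $\bar Y\setminus Y$ has codimension at least $3$.

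Embed $\bar Y$ in a projective space, and let $X_0$ be a general linear section of dimension $2$. It is an irreducible projective surface contained in $Y$. By (T3), the open set $X_0\cap Y_\reg$ is smooth, and its inclusion in $Y_\reg$ is an isomorphism on $\pi_1$. Let $X\to X_0$ be a projective resolution that is an isomorphism over this open set. By (T1), $\pi_1(X_0\cap Y_\reg)\to\pi_1(X)$ is onto.
\end{proof}

Thus $\pi_1(X)$ is polycyclic, and by (T4) it is virtually nilpotent. Choose a torsion-free nilpotent subgroup of finite index
\[
\Gamma\subset\pi_1(X).
\]
It is the fundamental group of a finite \'etale cover of $X$, which is a smooth projective surface. It remains to compute the class of $\Gamma$.

\section{The lower bound}

\begin{prop}\label{lower}
We have $\gamma_3\Gamma\ne1$. If $e\ge2$, then $\gamma_4\Gamma\neq1$, and no subgroup of finite index in $\Gamma$ is metabelian.
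\end{prop}

\begin{proof}
Let $\Theta=\bigwedge^2(R\otimes\Q)$. It is a $\Lambda$-module, and so defines a local system on every variety over $A$. Give $\tilde R=R\times\Theta$ the group law
\[
(r,\theta)(r',\theta')=(r+r',\ \theta+\theta'+\tfrac12\,r\wedge r').
\]
The group $\Lambda$ acts on $\tilde R$, and $\tilde R\rtimes\Lambda$ is an extension of $R\rtimes\Lambda$ by $\Theta$. Let
\[
\eta\in H^2(R\rtimes\Lambda,\Theta)=H^2(P,\Theta)
\]
be its class.

Regard the $p_i$ as maps $Y\to P$ over $A$. The class $\sum_ip_i^*\eta\in H^2(Y,\Theta)$ is $\Sd$-invariant. We have
\[
H^2(Y,\Theta)^{\Sd}=H^2(S,\Theta)=H^2(A^\circ,\Theta)=H^2(A,\Theta)=H^2(\Lambda,\Theta).
\]
The first equality is the transfer isomorphism for $S=Y/\Sd$ with rational coefficients. The others hold because $S$ is a vector bundle over $A^\circ$, the set $A\setminus A^\circ$ is finite with $\dim A\ge3$, and $A$ is aspherical. So $\sum_ip_i^*\eta$ is the pullback of a class $\eta_0\in H^2(\Lambda,\Theta)$.

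The $d$-fold fibre power of $P$ over $A$ is aspherical, with fundamental group $Q=R^d\rtimes\Lambda$. Let
\[
1\to\Theta\to\hat Q\to Q\to1
\]
be the extension with class $\sum_i\operatorname{pr}_i^*\eta-\eta_0$. The group $\hat Q$ acts on $\Theta$ through $\Lambda$. Over $R^d$ the extension is central, and the commutator of lifts of $(r_i)$ and $(r_i')$ is
\begin{equation}\label{comm}
\sum_ir_i\wedge r_i' .
\end{equation}

The class of this extension pulls back to zero in $H^2(Y,\Theta)$. The map $H^2(\pi_1(Y),\Theta)\to H^2(Y,\Theta)$ is injective, so $\pi_1(Y)\to Q$ lifts to a homomorphism $\pi_1(Y)\to\hat Q$.

Let $J\subset\hat Q$ be the image of any subgroup of finite index in $\pi_1(X)$. By Propositions \ref{fibre} and \ref{surface} and by \eqref{exact}, the image of $\pi_1(X)$ in $Q$ contains $R_0^d$ and maps onto $\Lambda$. So for some integer $u\ge1$, the image of $J$ in $Q$ contains $uR_0^d$, and its image in $\Lambda$ contains $u\Lambda$.

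For $r,r'\in uR$, choose lifts $\alpha,\alpha'\in J$ of
\[
(r,-r,0,0,\dots,0)\quad\text{and}\quad(r',0,-r',0,\dots,0).
\]
By \eqref{comm}, $[\alpha,\alpha']=r\wedge r'$. If $\tilde\lambda\in J$ lies over $\lambda\in u\Lambda$, then $[\tilde\lambda,\theta]=(\lambda-1)\theta$ for $\theta\in\Theta$. Consequently
\[
(\lambda-1)^j(r\wedge r')\in\gamma_{j+2}J\qquad(j\ge0).
\]

Choose $\lambda\in u\Lambda$, and $r$ in the first summand $uR_1$ of $uR$, with $\varepsilon:=E(\lambda,\bar r)\ne0$.

First take $r'$ in the same summand with $\bar r'=\lambda$. By \eqref{action}, $\lambda$ fixes $r'$, and
\[
(\lambda-1)(r\wedge r')=\varepsilon\,\tau_1\wedge r'\ne0 .
\]
Thus $\gamma_3J\ne1$.

If $e\ge2$, take instead for $r'$ the copy of $r$ in the second summand. Then $\lambda\cdot r=r+\varepsilon\tau_1$ and $\lambda\cdot r'=r'+\varepsilon\tau_2$, so
\[
(\lambda-1)^2(r\wedge r')=2\varepsilon^2\,\tau_1\wedge\tau_2\ne0 .
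\]
Thus $\gamma_4J\ne1$. Finally, $[\tilde\lambda,\alpha]$ and $[\tilde\lambda,\alpha']$ are lifts of $\varepsilon(\tau_1,-\tau_1,0,\dots,0)$ and $\varepsilon(\tau_2,0,-\tau_2,0,\dots,0)$. By \eqref{comm} their commutator is $\varepsilon^2\tau_1\wedge\tau_2\ne0$. So $J$ is not metabelian.
\end{proof}

\section{The upper bound}

\begin{prop}\label{upper}
We have $\gamma_5\Gamma=1$. If $e=1$, then $\gamma_4\Gamma=1$.
\end{prop}

\begin{proof}
All fundamental groups in this proof are polycyclic, so their Malcev Lie algebras are finite-dimensional.

Let $\mathfrak r=\g(\Phi)$. By (T5), $\mathfrak r/[\mathfrak r,\mathfrak r]$ has weights in $\{-1,-2\}$. By Proposition \ref{fibre}, the morphism of mixed Hodge structures $\mathfrak r\to H_1(P_z^d,\Q)$ has image $R_0^d\otimes\Q$ and central kernel. The bracket therefore induces a surjection of mixed Hodge structures
\[
\textstyle\bigwedge^2(R_0^d\otimes\Q)\longrightarrow[\mathfrak r,\mathfrak r].
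\]
The source has weights at least $-4$. Hence $W_{-5}\mathfrak r=0$.

The part of weight $-4$ in the source is $\bigwedge^2W_{-2}(R_0^d\otimes\Q)$. If $e=1$, then $W_{-2}(R_0^d\otimes\Q)\subset(\Q\tau_1)^d$. The bracket vanishes on this part by the last assertion of Proposition \ref{fibre}. So in this case $W_{-4}\mathfrak r=0$.

Let $\tilde Y\to Y_\reg$ be the finite \'etale cover corresponding to the preimage of $\Gamma$ in $\pi_1(Y_\reg)$. Let $\tilde\Phi$ be a component of the preimage of $\Phi$. Since $G$ is nilpotent, $\g(\tilde\Phi)\to\mathfrak r$ is an isomorphism. By \eqref{exact}, the sequence $\pi_1(\tilde\Phi)\to\pi_1(\tilde Y)\to\Lambda$ is exact, and the image in $\Lambda$ has finite index. Malcev completion is right exact, so we get an exact sequence of mixed Hodge structures
\[
\mathfrak r\to\g(\tilde Y)\to H_1(A,\Q)\to0 .
\]

Now $H_1(A,\Q)$ is pure of weight $-1$. By strictness, $W_{-j}\g(\tilde Y)$ is the image of $W_{-j}\mathfrak r$ for $j\ge2$. Also $\gamma_j\g(\tilde Y)\subset W_{-j}\g(\tilde Y)$. So $\g(\tilde Y)$ has class at most $4$, and at most $3$ when $e=1$. The same bounds hold for $\Gamma$, which is a torsion-free nilpotent quotient of $\pi_1(\tilde Y)$.
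\end{proof}

\begin{proof}[Proof of the Theorem]
The group $\Gamma$ is torsion-free nilpotent and is the fundamental group of a smooth projective surface. By Propositions \ref{lower} and \ref{upper}, it has class exactly $3$ if $e=1$. If $e\ge2$, it has class exactly $4$ and is not virtually metabelian.

It maps onto a subgroup of finite index in $\Lambda\cong\Z^{2n}$, so its Hirsch length is at least $2n$. Simple abelian varieties exist in every dimension, and Hirsch length is a commensurability invariant. So each of the two classes is realized by infinitely many commensurability classes of groups.
\end{proof}

The bound $4$ in this construction comes from the fact that $H_1$ of a smooth variety has weights at least $-2$, so that $\bigwedge^2R$ has weights at least $-4$. Whether torsion-free nilpotent K\"ahler groups of class at least $5$ exist remains open.

\begin{thebibliography}{CDHP}

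\bibitem[ATV]{ATV} M. Amram, M. Teicher, U. Vishne, \emph{The fundamental group of Galois cover of the surface $\mathbb T\times\mathbb T$}, arXiv:math/0501318.

\bibitem[AN]{AN} D. Arapura, M. Nori, \emph{Solvable fundamental groups of algebraic varieties and K\"ahler manifolds}, Compositio Math. 116 (1999), 173--188.

\bibitem[BPS]{BPS} F. Bastianelli, G. P. Pirola, L. Stoppino, \emph{Galois closure and Lagrangian varieties}, Adv. Math. 225 (2010).

\bibitem[Ca]{Ca} F. Campana, \emph{Remarques sur les groupes de K\"ahler nilpotents}, Ann. Sci. \'Ecole Norm. Sup. 28 (1995), 307--316.

\bibitem[CDHP]{CDHP} J. Cao, Y. Deng, C. D. Hacon, M. P\u aun, \emph{Two-step nilpotent monodromy of local systems on special varieties}, arXiv:2603.14539.

\bibitem[CT]{CT} J. Carlson, D. Toledo, \emph{Quadratic presentations and nilpotent K\"ahler groups}, J. Geom. Anal. 5 (1995); erratum, ibid. 7 (1997).

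\bibitem[De]{De} T. Delzant, \emph{L'invariant de Bieri--Neumann--Strebel des groupes fondamentaux des vari\'et\'es k\"ahl\'eriennes}, Math. Ann. 348 (2010), 119--125.

\bibitem[GM]{GM} M. Goresky, R. MacPherson, \emph{Stratified Morse Theory}, Springer, 1988.

\bibitem[Hai]{Hain} R. Hain, \emph{The de Rham homotopy theory of complex algebraic varieties I}, $K$-Theory 1 (1987), 271--324.

\bibitem[Has]{Has} K. Hasegawa, \emph{A note on compact solvmanifolds with K\"ahler structures}, Osaka J. Math. 43 (2006), 131--135.

\bibitem[JL]{JL} T. Jiang, J. Li, \emph{Virtual two-step nilpotency of the fundamental groups of special quasi-K\"ahler manifolds}, arXiv:2611.14283.

\bibitem[Li]{Li} C. Liedtke, \emph{Natural central extensions of groups}, arXiv:math/0505285.

\bibitem[Mo]{Mo} J. Morgan, \emph{The algebraic topology of smooth algebraic varieties}, Publ. Math. IH\'ES 48 (1978), 137--204.

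\bibitem[No]{No} M. Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983), 305--344.

\bibitem[PR]{PR} S. Polevoy, V. Rogov, \emph{An affine surface with 3-step nilpotent fundamental group}, arXiv:2611.27475.

\bibitem[R1]{R1} V. Rogov, \emph{O-minimal geometry of higher Albanese manifolds}, arXiv:2505.07632.

\bibitem[R2]{R2} V. Rogov, \emph{Topology of higher Albanese maps and aspherical varieties with nilpotent fundamental group}, arXiv:2607.19013.

\bibitem[Sh]{Sh} T. Shimoji, \emph{Mixed Hodge structures on the strictly upper triangular Lie algebras}, arXiv:2610.23505.

\bibitem[SV]{SV} A. Sommese, A. Van de Ven, \emph{Homotopy groups of pullbacks of varieties}, Nagoya Math. J. 102 (1986), 79--90.

\end{thebibliography}

\end{document}
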